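\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{mathtools,amssymb,mathrsfs,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\sP}{\mathscr P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Higher order uniformity with exponent $5/9$]{Higher order uniformity of the primes in intervals of length $X^{5/9+\varepsilon}$}
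\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show unconditionally that the M\"obius function, and the von Mangoldt function minus its Cram\'er model, are Gowers uniform on every interval $(X,X+X^{5/9+\eps}]$. The previous exponent was $3/5$. We obtain an asymptotic formula for linear equations in primes in the same range.

The new ingredient is a way of inserting a small prime factor into a smooth variable, with a power saving. We average the sum along polynomial curves and compare long walks in a graph whose edges are these curves. Repeated insertion turns every term of Heath-Brown's identity into a type I or type II sum.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Higher order uniformity results}
Let
\[
\Lambda_X^\sharp(n)=\frac{\mathcal P}{\varphi(\mathcal P)}\1_{(n,\mathcal P)=1},\qquad \mathcal P=\prod_{p<\exp(\log^{1/10}X)}p,
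\]
be the Cram\'er model of the von Mangoldt function. Matom\"aki, Shao, Tao and Ter\"av\"ainen \cite{MSTT} proved that $\Lambda-\Lambda_X^\sharp$ is Gowers uniform on $(X,X+H]$ once $H\geq X^{5/8+\eps}$, and that $\mu$ is once $H\geq X^{3/5+\eps}$. Ter\"av\"ainen \cite{Ter} made the first result quantitative. Matom\"aki, Pandey, Pliego, Ter\"av\"ainen and Wang \cite[Theorem 1.1]{MPPTW} lowered its exponent to $3/5$. Below $3/5$, a product of five variables of size $X^{1/5}$ is no longer a type II sum. Our main result passes this barrier.

\begin{theorem}[Higher order uniformity]\label{thm:gowers}
Fix an integer $s\geq1$ and $\eps>0$. For $X^{5/9+\eps}\leq H\leq X$ we have, as $X\to\infty$,
\[
\|\Lambda-\Lambda_X^\sharp\|_{U^s(X,X+H]}=o_{s,\eps}(1),\qquad \|\mu\|_{U^s(X,X+H]}=o_{s,\eps}(1).
\]
\end{theorem}

This will follow from an estimate for correlations with nilsequences, which improves \cite[Theorem 1.2]{MPPTW} in the same way.

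\begin{theorem}[Nilsequence discorrelation]\label{thm:nil}
Let $d,D,A\geq1$, $\eps>0$, $0<\delta<1/2$, $X\geq3$ and $X^{5/9+\eps}\leq H\leq X$. Let $G/\Gamma$ be a filtered nilmanifold whose degree, dimension and complexity are bounded by $d$, $D$ and $1/\delta$, and let $F\colon G/\Gamma\to\C$ have Lipschitz norm at most $1/\delta$. Then for $f\in\{\mu,\Lambda-\Lambda_X^\sharp\}$ and every polynomial sequence $g\colon\Z\to G$,
\[
\Big|\sum_{X<n\leq X+H}f(n)F(g(n)\Gamma)\Big|^*\ll_{A,\eps,d,D}\delta^{-3}\frac{H}{\log^AX}.
\]
\end{theorem}

\textbf{Remarks.}
\begin{enumerate}
\item For linear phases, Pliego and Wang \cite{PW} reached the exponent $0.58$, for $\mu$ with a small logarithmic saving and for $\Lambda$ on minor arcs. Theorem~\ref{thm:nil} covers both cases, as $5/9=0.555\ldots$.
\item Taking $F=1$ gives the prime number theorem in intervals of length $X^{5/9+\eps}$. These are shorter than the intervals of length $X^{17/30+\eps}$ of Guth and Maynard \cite{GM}, whose large value estimate is one of our inputs.
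\item A proof of the generalised Riemann hypothesis (GRH) was recently announced by Alp\"oge; see \cite{Liu} for a written account. We make no use of it. GRH gives the exponent $1/2$ for $F=1$, but we do not know how to improve the exponent in our theorems by assuming it.
\end{enumerate}

\subsection{A result on short patterns in the primes}
In \cite[Section 10]{MSTT}, Gowers uniformity in short intervals is converted into a count of prime patterns. That argument applies unchanged and gives the following extension of \cite[Theorem 1.7]{MSTT} and of its analogue in \cite{MPPTW}.

\begin{corollary}[Linear equations in primes]
Let $X^{5/9+\eps}\leq H\leq X^{1-\eps}$. Let $\psi_1,\dots,\psi_t\colon\Z^k\to\Z$ be affine linear forms with $|\psi_i(0)|\leq LX$, whose linear parts are non-zero, pairwise linearly independent, and have coefficients bounded by $L$. Put $\Lambda(n)=0$ for $n\leq0$. Then for every convex $\mathcal K\subset(X,X+H]^k$,
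\[
\sum_{\mathbf n\in\mathcal K\cap\Z^k}\prod_{i\leq t}\Lambda(\psi_i(\mathbf n))=\operatorname{vol}\{\mathbf x\in\mathcal K:\min_i\psi_i(\mathbf x)>0\}\prod_p\beta_p+o_{k,t,L,\eps}(H^k),
\]
where $\beta_p=\E_{\mathbf n\in(\Z/p\Z)^k}\prod_{i\leq t}\frac p{p-1}\1_{p\nmid\psi_i(\mathbf n)}$.
\end{corollary}

\subsection{Plan for the paper}
Consider a sum over $lmn\in(X,X+H]$ in which $l$ and $m$ have arbitrary coefficients and $n$ runs over an interval. We want to replace $n$ by $pn'$, where $p$ is a prime of size $X^\eta$. This amounts to showing that the sum is small when $n$ is weighted by $w(n)$, the average over $p$ of $p\1_{p\mid n}-1$.

We cover the triples $(l,m,n)$ evenly by polynomial curves $(l(j),m(j),n(j))$ with $n(j)$ linear, and view each curve as an edge joining the polynomials $l(\cdot)$ and $m(\cdot)$. If there are many more edges than vertices, then many long walks share the same endpoints. The coefficients of $l$ and $m$ cancel along a walk. The products of the functions $j\mapsto w(n(j))$ along two different walks are nearly orthogonal, even after twisting by nilsequences. This forces the weighted sum to be small.

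Section~\ref{sec:dirichlet} records the Dirichlet polynomial estimates we need, and Section~\ref{sec:walks} contains the argument with walks. We apply it to trilinear sums in Section~\ref{sec:trilinear} and to mean squares in Section~\ref{sec:meansquare}. The theorems are proved in Section~\ref{sec:proof}. Two counting lemmas are left to Section~\ref{sec:counting}.

Several ingredients have precedents. Covering a neighbourhood of a hyperbola by lines is the basis of the type $I_2$ estimate in \cite{MSTT}, and we rely on the type I and type II inverse theorems of that paper. The benefit of a small prime factor in short interval problems was shown by Matom\"aki and Radziwi\l\l\ \cite{MR} and by Matom\"aki and Ter\"av\"ainen \cite{MT}. Walks weighted by $\1_{p\mid n}-1/p$ were studied, in a different graph, by Helfgott and Radziwi\l\l\ \cite{HR}.

\subsection{Limiting cases}
The natural goal is the exponent $1/2$, and we do not reach it. Two configurations become critical at $5/9$. Six variables of size $X^{1/6}$ are at the edge of Proposition~\ref{prop:meansquare}. Three variables of size $X^{5/18}$ and one of size $X^{1/6}$ are at the edge of Proposition~\ref{prop:trilinear}. GRH would remove the first obstruction, but it does not seem to affect the second.

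\subsection{Notation}
Terminology for nilmanifolds follows \cite[Section 2.3]{MSTT}. The symbol $|\sum_{n\in\cI}f(n)|^*$ denotes the largest modulus of a sum of $f$ over an arithmetic progression in $\cI$. We put $\|f\|_{U^s(\cI)}=\|f\1_\cI\|_{U^s(\Z)}/\|\1_\cI\|_{U^s(\Z)}$, with the usual Gowers norm on $\Z$. We write $[J]=\{1,\dots,J\}$, $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to $\Z$.

From now on $d,D$ and a small $\eps>0$ are fixed, $X$ is large, and
\begin{equation}\label{eq:parameters}
U=X^{4/9-\eps},\quad H_0=X/U,\quad \kappa=\eps/1000,\quad J=\lfloor X^\kappa\rfloor,\quad P=X^\eta,\quad T_0=\exp(\log^{1/4}X).
\end{equation}
Here $\eta>0$ is sufficiently small in terms of $\eps,d,D$ only. The letter $c$ denotes a positive constant that may vary. Implied constants may depend on all fixed parameters, including those implicit in hypotheses.

A function is \emph{divisor-bounded} if it is $\ll\tau(n)^{O(1)}\log^{O(1)}X$. By Shiu's theorem \cite{Shiu}, such a function has mean modulus $\ll\log^{O(1)}X$ on any subinterval of $[1,X^2]$ of length at least $X^{1/10}$. A nilsequence is \emph{admissible} if it has degree at most $d$, dimension at most $D$, and complexity and Lipschitz norm $\log^{O(1)}X$.

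\section{Mean and large value results for Dirichlet polynomials}\label{sec:dirichlet}

The mean value theorem \cite[Theorem 9.1]{IK} states that for real $T$ and $V\geq1$,
\begin{equation}\label{eq:MVT}
\int_{T-V}^{T+V}\Big|\sum_{n\leq N}\alpha(n)n^{-it}\Big|^2\dd t\ll(V+N)\sum_{n\leq N}|\alpha(n)|^2.
\end{equation}
The next lemma is a standard consequence of the Vinogradov--Korobov zero-free region, Siegel's theorem and van der Corput's method; compare \cite[Lemma 3.9]{MSTT}.

\begin{lemma}[Pointwise bounds]\label{lem:pointwise}
Fix $c_0>0$. Let $X^{c_0}\leq N\leq X$, let $I\subset(N,2N]$ be an interval, and let $\chi$ be a character of modulus $\log^{O(1)}X$. Let $b$ be $1$, $\mu$ or the indicator of the primes. For $T_0\leq|t|\leq X^{d+3}$ and any $A$,
\[
\sum_{n\in I}b(n)\chi(n)n^{-it}\ll N\log^{-A}X.
\]
If $b=1$ and $|t|\geq X^{1/4}$, the sum is $\ll N^{1-c}$, where $c=c(c_0,d)$.
\end{lemma}

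\begin{lemma}[Large values]\label{lem:large}
Fix $c_1>0$. Let $X^{1/18}\leq N\leq X^{1/6-\eps/2}$, $|\alpha(n)|\leq1$ and $0\leq\sigma\leq1-c_1$. In an interval of length $2U$, the number $\mathcal R$ of $1$-separated points with $|\sum_{N<n\leq2N}\alpha(n)n^{-it}|\geq N^\sigma$ is $\ll X^{1-\sigma-c_2}$, for some $c_2=c_2(c_1,\eps)>0$.
\end{lemma}

\begin{proof}
For $\sigma\leq1/2$ use $\mathcal R\ll U$. Otherwise take $k$ maximal with $N^k=X^\beta\leq X^{1/2-\eps}$. Then $k\geq3$, so $\beta\geq3/8-\eps$. We split the $k$-th power of the polynomial dyadically and apply the mean value and Huxley bounds \cite[Theorem 9.7, Corollary 9.9]{IK} and the Guth--Maynard bound \cite[Theorem 1.1]{GM}. With $u=4/9-\eps$, these give
\[
\mathcal R\ll X^{o(1)}\big(X^{2\beta(1-\sigma)}+X^{\min\{E_1,E_2,E_3\}}\big),
\]
where
\[
E_1=u+\beta(1-2\sigma),\quad E_2=u+\beta(4-6\sigma),\quad E_3=\max\{\beta(\tfrac{18}5-4\sigma),\,u+\beta(\tfrac{12}5-4\sigma)\}.
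\]
The first term is acceptable since $2\beta\leq1-2\eps$. If $\beta\geq7/18$, then $E_1\leq1-\sigma-\eps$ for $\sigma\leq3/4$, and $E_2\leq1-\sigma-\eps$ for $\sigma\geq3/4$.

Suppose that $\beta<7/18$. For $\sigma\leq0.721$ we have $E_1\leq\frac{59}{72}-\frac34\sigma$, which is less than $1-\sigma$ because $\sigma<13/18$. For $\sigma\geq0.721$ we have
\[
E_3\leq\max\{0,\ \tfrac75-\tfrac{14}9\sigma,\ \tfrac{121}{90}-\tfrac32\sigma+O(\eps)\},
\]
which is less than $1-\sigma$ because $\sigma>18/25>31/45$. These inequalities hold with a uniform margin.
\end{proof}

\section{Inserting a prime via walks in a graph}\label{sec:walks}

Let $\sP$ be the set of primes in $(P,2P]$, and put
\[
w_p(n)=p\1_{p\mid n}-1,\qquad w(n)=\frac1{|\sP|}\sum_{p\in\sP}w_p(n).
\]
A non-zero integer of size $X^{O(1)}$ has $O(1)$ prime factors in $\sP$, so $w(n)\ll\log X$ for such $n$.

Given $\Delta=\log^{-O(1)}X$, split $(P,2P]$ into $O(1/\Delta)$ intervals $(P_i,P_{i+1}]$ with $P_{i+1}\leq(1+\Delta)P_i$. Let $\sigma_i(p)=p/|\sP|$ for primes $p$ in the $i$-th interval, and $\sigma_i=0$ elsewhere. Since $1+w=\sum_i\sigma_i*1$, any interval $I\subset(N,2N]$ with $X^{1/10}\leq N\leq X$ satisfies
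\begin{equation}\label{eq:insert}
\1_I=\sum_i\sigma_i*\1_{I/P_i}-w\1_I+E.
\end{equation}
Here $E\ll\log X$, and $E$ is supported within $O(\Delta N)$ of the endpoints of $I$. Our task is to show that $w\1_I$ is negligible.

\begin{definition}
A \emph{line} is a polynomial $n(j)=n+qj$ with integers $1\leq n,q\leq X$ having no common prime factor in $\sP$. Its \emph{root} is $-n/q$.

A function on $[J]$ is \emph{structured} if it is the product of
\begin{itemize}
\item a nilsequence of degree at most $\lceil(d+2)/\kappa\rceil$, dimension at most $D$, and complexity and Lipschitz norm $\log^{O(1)}X$;
\item a $1$-bounded function of period $\log^{O(1)}X$;
\item the indicator of a union of $O(1)$ intervals.
\end{itemize}
\end{definition}

We use a lemma of Leng, Sah and Sawhney \cite[Lemma 2.1]{LSS}. Given $k$ polynomial orbits on nilmanifolds of bounded degree and dimension and of complexity $M$, it partitions $[J]$ into at most $2J^{1-c}$ arithmetic progressions, on each of which every orbit has diameter at most $M^{O(1)}J^{-c}$. The constant $c$ depends only on $k$, the degree and the dimension. Refining this partition gives the following fact.
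\begin{enumerate}[label=(S)]
\item If $\phi$ is a product of at most $k$ structured functions, then $[J]$ splits into $O(J^{1-c})$ progressions on each of which $\phi$ varies by $O(J^{-c})$. Here $c=c(k,\eps,d,D)$.
\end{enumerate}

\begin{lemma}[Orthogonality]\label{lem:orth}
Let $n_i(j)=n_i+q_ij$, $1\leq i\leq k$, be lines, and suppose that the root of $n_1(\cdot)$ differs from all the other roots. Let $\phi$ be a product of at most $k$ structured functions. If $\eta$ is small in terms of $k,\eps,d,D$, then
\[
\E_{j\in[J]}\,\phi(j)\prod_{i\leq k}w(n_i(j))\ll P^{-1}\log^{O(1)}X.
\]
\end{lemma}

\begin{proof}
By (S) we may assume that $\phi$ is constant on each of $O(J^{1-c})$ progressions partitioning $[J]$, and that $P^{2k+1}\leq J^c$. Expand $w(n_1(j))$ as an average over $p\in\sP$. For every line and every $p\in\sP$ we have $\E_j|w_p(n(j))|\ll1$. We may therefore discard the $O(1)$ primes dividing $q_1\prod_{i>1}(n_1q_i-n_iq_1)$.

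For a remaining prime $p$, no $j$ has both $p\mid n_1(j)$ and $p\mid n_i(j)$ with $i>1$. Hence $\E_j|w_p(n_1(j))w_p(n_i(j))|\ll1$. At a cost of $P^{-1}\log^{O(1)}X$ we can thus replace $\prod_{i>1}w(n_i(j))$ by
\[
\Psi_p(j)=|\sP|^{1-k}\sum_{p_2,\dots,p_k\in\sP\setminus\{p\}}\ \prod_{i>1}w_{p_i}(n_i(j))\ll\log^{O(1)}X.
\]

Let $S_p$ be the union of the progressions whose common difference is divisible by $p$; singletons are given difference $1$. On any other progression, the Chinese remainder theorem shows that $w_p(n_1(j))\prod_{i>1}w_{p_i}(n_i(j))$ sums to zero over a full period. The sum of $w_p(n_1(j))\Psi_p(j)$ over such a progression is therefore $O(P^{2k})$. The total contribution of $j\notin S_p$ to the average is $\ll P^{2k}J^{-c}\log^{O(1)}X$, which is acceptable.

Finally, $w_p(n_1(j))$ has sum $O(P)$ over $[J]$ and over each progression outside $S_p$. So its sum over $S_p$ is $O(PJ^{1-c})$. As $|w_p|\leq w_p+2$, we get
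\[
\sum_{j\in S_p}|w_p(n_1(j))|\ll|S_p|+PJ^{1-c}.
\]
Each common difference has $O(1)$ prime factors in $\sP$, so $\sum_p|S_p|\ll J$. Averaging over $p$ completes the proof.
\end{proof}

\begin{proposition}[Walks]\label{prop:walks}
Let $\cE$ be the edge set of a bipartite multigraph with vertex classes $\cL,\cM$ of size at most $X^{10}$. Suppose that each edge $\gamma$, with endpoints $l_\gamma$ and $m_\gamma$, carries a structured function $\phi_\gamma$ and either one line or two lines with different roots. Let $w_\gamma(j)$ be the product of $w(n(j))$ over these lines.

Suppose that at most $\nu_\cL$ edges at a vertex of $\cL$ carry any given root, and at most $\nu_\cM$ at a vertex of $\cM$. If
\begin{equation}\label{eq:dense}
|\cE|\geq J^2\max\{\nu_\cL|\cL|,\ \nu_\cM|\cM|\},
\end{equation}
then for all $1$-bounded functions $\alpha,\beta$,
\[
\E_{\gamma\in\cE}\E_{j\in[J]}\,\alpha(l_\gamma,j)\beta(m_\gamma,j)\phi_\gamma(j)w_\gamma(j)\ll X^{-c}.
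\]
\end{proposition}

\begin{proof}
Let $\delta$ be the modulus of the left side, and put $\psi_\gamma=\phi_\gamma w_\gamma$ and $k=\lceil10/\kappa\rceil$. Give $\cL$ and $\cM$ the probability measures proportional to degree. Define $T_j\colon L^2(\cL)\to L^2(\cM)$ by
\[
T_jf(m)=\E_{\gamma:\,m_\gamma=m}\psi_\gamma(j)f(l_\gamma).
\]
With $\alpha_j=\alpha(\cdot,j)$ we have $\delta\leq\E_j\|T_j\alpha_j\|$. Since $\|\alpha_j\|\leq1$, Jensen's inequality and the spectral theorem give
\[
\delta^{2k}\leq\E_j\langle(T_j^*T_j)^k\alpha_j,\alpha_j\rangle=\E_j\E_{\mathcal W}\,\alpha(v,j)\overline{\alpha(v',j)}\Psi_{\mathcal W}(j).
\]
Here $\mathcal W=(\gamma_1,\dots,\gamma_{2k})$ is the stationary random walk, starting at $v\in\cL$ and ending at $v'\in\cL$, and $\Psi_{\mathcal W}=\psi_{\gamma_1}\overline{\psi_{\gamma_2}}\cdots\overline{\psi_{\gamma_{2k}}}$. Let $\mathcal W'$ be a copy of $\mathcal W$ that has the same endpoints and is conditionally independent of $\mathcal W$ given them. By the Cauchy--Schwarz inequality,
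\begin{equation}\label{eq:twowalks}
\delta^{4k}\leq\E_{\mathcal W,\mathcal W'}\E_j\,\Psi_{\mathcal W}(j)\overline{\Psi_{\mathcal W'}(j)}.
\end{equation}

Call a vertex \emph{heavy} if its degree is at least $J\nu_\cL$ or $J\nu_\cM$, according to its class. By \eqref{eq:dense}, the other vertices have measure at most $1/J$ in each class. A step from a heavy vertex carries a prescribed root with probability at most $1/J$. Hence, with probability $1-O(1/J)$, the walk $\mathcal W'$ is \emph{regular}, meaning that its vertices are heavy and its roots are all distinct.

Let $\pi(v,v')$ be the probability that the walk from $v$ ends at $v'$. The walk $\mathcal W$ carries at most $4k$ roots. Given $\mathcal W$, the probability that $\mathcal W'$ is regular and carries only these roots is at most $(4k/J)^{2k}/\pi(v,v')$. Now $\E_{\mathcal W}\,\pi(v,v')^{-1}\leq|\cL|\leq X^{10}$, so this event has probability $O(1/J)$.

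Outside an event of probability $O(1/J)$, therefore, some root occurs exactly once among the at most $8k$ lines of $\mathcal W$ and $\mathcal W'$. Lemma~\ref{lem:orth} then applies to the inner average in \eqref{eq:twowalks}. On the exceptional event we use the trivial bound $\log^{O(1)}X$. Thus $\delta^{4k}\ll P^{-1}\log^{O(1)}X$.
\end{proof}

The edges of our graphs will be curves that cover the range of summation evenly. The next two lemmas are used to verify this.

\begin{lemma}[Averaging along curves]\label{lem:average}
Let $\Omega_0\subset\Omega$ and $K>0$. For $1/2\leq\lambda\leq2$ let $\cE(\lambda)$ be a finite set of maps $\gamma\colon\Z\to\Omega$, increasing with $\lambda$. Suppose that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item if $\gamma\in\cE(\lambda)$, $\lambda\leq3/2$ and $|j|\leq J$, then $\gamma(\cdot+j)\in\cE(\lambda+O(1/J))$;
\item the number of $\gamma\in\cE(\lambda)$ with $\gamma(0)=v$ is $O(K)$ for every $v\in\Omega$, and is $K(1+O(|\lambda-1|+1/J))$ for $v\in\Omega_0$.
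\end{enumerate}
Then for finitely supported $S\colon\Omega\to\C$,
\[
\sum_vS(v)=\frac1K\sum_{\gamma\in\cE(1)}\E_{j\in[J]}S(\gamma(j))+O\Big(\frac1J\sum_v|S(v)|+\sum_{v\notin\Omega_0}|S(v)|\Big).
\]
\end{lemma}

\begin{proof}
Shift by $\pm j$ and use (a). The number of $\gamma\in\cE(1)$ with $\gamma(j)=v$ then lies between the two counts in (b) for $\lambda=1\pm O(1/J)$.
\end{proof}

\begin{lemma}\label{lem:lattice}
Let $\theta,\theta_0\in\R$, $\rho>0$ and $Q\geq Z\geq1$. Suppose that $\|h\theta\|\geq Z/Q$ for all integers $1\leq h\leq Z/\rho$. The number of $(a,b)\in\Z^2$ with $a$ in a given interval of length $Q$ and $|b+\theta a+\theta_0|\leq\rho$ is $2\rho Q(1+O(1/Z))$. For a prime $p\leq Z$, at most $O(\rho Q/p)$ of these have $p\mid a$.
\end{lemma}

This is proved in Section~\ref{sec:counting}.

\section{A trilinear estimate}\label{sec:trilinear}

\begin{proposition}\label{prop:trilinear}
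Let $1\leq L,M,N\leq U$ and $LMN\asymp X$. Suppose that one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For some $R\in\{2,3,4\}$,
\[
N\geq J^{100}U^{1/R},\qquad LM\geq J^{100}U^{2-1/R},\qquad N^2\min\{L,M\}^R\geq J^{100}U^{R+1/R}.
\]
\item $MN\geq J^{100}U^{3/2}$ and $LN^2\geq J^{100}U^2$.
\end{enumerate}
Let $\alpha,\beta$ be divisor-bounded and supported on $l\asymp L$ and $m\asymp M$. Let $I\subset(N,2N]$ and $\cI\subset[X,4X]$ be intervals with $|\cI|\leq H_0$, and let $q_0\leq\log^{O(1)}X$. Then for every $a_0$ and every admissible nilsequence,
\[
\sum_{\substack{lmn\in\cI,\ n\in I\\ lmn\equiv a_0\ (q_0)}}\alpha(l)\beta(m)w(n)F(g(lmn)\Gamma)\ll H_0X^{-c}.
\]
\end{proposition}

The proof needs a bound for the number of lattice points near a hyperbola at which the slope is close to a simple fraction. We prove it in Section~\ref{sec:counting}.

\begin{lemma}\label{lem:bad}
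Let $R\in\{2,3,4\}$, $V_1,V_2\leq U$ and $Y\asymp V_1V_2\geq J^{100}U^{2-1/R}$. Put
\[
W=J^{11}U^{1-1/R},\qquad h_0=J^{11}U/V_2.
\]
There are $O(J^{12}W)$ pairs $v_1\asymp V_1$, $v_2\asymp V_2$ such that $v_1v_2=Y+O(Y/U)$ and $\|hv_2/v_1\|<2W/V_1$ for some $1\leq h\leq h_0$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:trilinear} assuming Lemmas~\ref{lem:lattice} and~\ref{lem:bad}]
In case (i) write $(v_1,v_2,v_3)=(l,m,n)$. In case (ii) write $(v_1,v_2,v_3)=(n,m,l)$ and put $R=2$. Let $V_1,V_2,V_3$ be the corresponding sizes. In both cases $V_1V_2\geq J^{100}U^{2-1/R}$, and so $V_1,V_2\geq J^{100}U^{1-1/R}$. Let $S(v_1,v_2,v_3)$ be the summand, extended by zero, and let $X_1$ be the left endpoint of $\cI$.

\textbf{Step 1: The curves.} Put
\[
r=R-1,\qquad \omega=U^{-1/R}J^{-3},\qquad Q_s=V_1\omega^s,\qquad \rho_s=\frac{V_2}{UJ^{3s}}\quad(1\leq s\leq r).
\]
In case (i) let $\mathcal Q$ be the set of primes in $(N\omega,2N\omega]$; note that $N\omega\geq J^{97}$. In case (ii) let $\mathcal Q=\{0\}$. Consider triples of integer polynomials
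\[
v_1(j)=v_1+\sum_{s=1}^ra_sj^s,\qquad v_2(j)=v_2+\sum_{s=1}^rb_sj^s,\qquad v_3(j)=v_3+qj\quad(q\in\mathcal Q),
\]
and write $x(j)=v_1(j)v_2(j)v_3(j)=\sum_sx_sj^s$. For a large constant $C$, let $\cE(\lambda)$ consist of the triples satisfying
\begin{gather}
\frac{V_i}{C\lambda}\leq v_i\leq C\lambda V_i,\qquad |x_0-X_1|\leq4\lambda H_0,\qquad \min_{1\leq h\leq h_0}\Big\|\frac{hv_2}{v_1}\Big\|\geq\frac W{\lambda V_1},\label{eq:base}\\
|a_s-3Q_s|\leq\lambda Q_s,\qquad |x_s|\leq\lambda v_1v_3\rho_s\qquad(1\leq s\leq r).\label{eq:slopes}
\end{gather}
For $1\leq s\leq r$ we have
\begin{equation}\label{eq:triangular}
\frac{x_s}{v_1v_3}=b_s+\frac{v_2}{v_1}a_s+\theta_s,
\end{equation}
where $\theta_s$ depends only on $v_1,v_2,v_3,q$ and the $a_t,b_t$ with $t<s$. Since $\rho_s\leq V_2\omega^s$, induction on $s$ gives $b_s\ll V_2\omega^s$. It follows that $x_s\ll X\omega^s$ for all $s$. Using this for $s\geq R$, and \eqref{eq:slopes} for $s\leq r$, we find that
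\begin{equation}\label{eq:xs}
x_s\ll H_0J^{-3s}\qquad(s\geq1).
\end{equation}

\textbf{Step 2: Even covering.} We check the hypotheses of Lemma~\ref{lem:average}. A shift by $|j|\leq J$ changes $v_i$ by $O(J\omega V_i)$ and $a_s$ by $O(J\omega Q_s)$. By \eqref{eq:xs} it changes $x_s$ by $O(H_0J^{-3s-2})$ for every $s\geq0$. For $h\leq h_0$ it changes $hv_2/v_1$ by $O(h_0J\omega V_2/V_1)=O(J^{-2}W/V_1)$. This proves (a).

Fix a point satisfying \eqref{eq:base}. We choose $q$, and then choose $(a_s,b_s)$ for $s=1,\dots,r$ in turn. We have $2J/\rho_s\leq h_0$, $J/Q_s\leq W/(2V_1)$ and $Q_s\geq J$. So by \eqref{eq:triangular}, Lemma~\ref{lem:lattice} applies with $Z=J$ and gives $4\lambda^2Q_s\rho_s(1+O(1/J))$ choices at stage $s$. Hence (b) holds with
\[
K=|\mathcal Q|\prod_{s=1}^r4Q_s\rho_s,
\]
and with $\Omega_0$ the set of points satisfying \eqref{eq:base} for $\lambda=1/2$. By Lemma~\ref{lem:bad}, applied for each $v_3$, the support of $S$ has $O(J^{12}WV_3)=O(H_0/J)$ points outside $\Omega_0$. By the divisor bound, at most $H_0X^{o(1)}$ points satisfy \eqref{eq:base}.

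We remove a few curves from $\cE(1)$. In case (i) we remove those with $q\mid n$. In case (ii) we remove those for which some $p\in\sP$ divides both $n$ and $a_1$. In either case $O(K/P)$ curves are removed through each point; in case (ii) this is the last part of Lemma~\ref{lem:lattice}. Call the remaining set $\cE$. For every curve in $\cE$, the polynomial $n(\cdot)$ is a line, and
\begin{equation}\label{eq:lifted}
\sum_vS(v)=\frac1K\sum_{\gamma\in\cE}\E_jS(\gamma(j))+O(H_0X^{o(1)}/P),\qquad |\cE|\ll KH_0X^{o(1)}.
\end{equation}
We may assume that $|\cE|\geq KH_0/J$, since otherwise the trivial bound suffices.

\textbf{Step 3: The graph.} Regard each curve as an edge joining the polynomials $l(\cdot)$ and $m(\cdot)$. It carries the line $n(\cdot)$ and the function
\[
\phi_\gamma(j)=\1_I(n(j))\,\1_\cI(x(j))\,\1_{x(j)\equiv a_0\,(q_0)}\,F(g(x(j))\Gamma).
\]
This function is structured. Indeed $\deg x\leq7$, so $g\circ x$ is polynomial for the filtration $(G_{\lceil i/7\rceil})_i$, which has degree at most $7d$. By \eqref{eq:lifted} and Proposition~\ref{prop:walks}, it remains to verify \eqref{eq:dense}.

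Note that $x(j)=X_1+O(H_0)$ for $0\leq j\leq r$, and $L,M\leq U$. So $n(\cdot)$ and either endpoint determine the other endpoint up to $O(1)$ choices.

In case (i) we have $(n,q)=1$, so the root determines $n(\cdot)$. Thus $\nu_\cL,\nu_\cM\ll1$. Also $|\cL|\ll L^R\omega^{rR/2}$ and $|\cM|\ll M^R\omega^{rR/2}$, while
\[
|\cE|\gg J^{-20}N^2\omega\,(LM/U)^R\omega^{rR/2}.
\]
Therefore $|\cE|/\max\{|\cL|,|\cM|\}\gg J^{-23}N^2\min\{L,M\}^RU^{-R-1/R}\geq J^{77}$.

In case (ii) we have
\[
|\cE|\gg J^{-7}LM^2N^2U^{-5/2},\qquad |\cL|\ll L,\qquad |\cM|\ll M^2U^{-1/2}.
\]
A given root forces $n(j)=t(n^*+q^*j)$ with fixed coprime $n^*,q^*$, and $n^*\gg U^{1/2}$. If $l$ is also given, then $tm$ lies in an interval of length $O(MNU^{-3/2})$. If instead $m(\cdot)$ is given, then $tl$ lies in an interval of length $O(LNU^{-3/2})$. The divisor bound gives
\[
\nu_\cL\ll X^{o(1)}MNU^{-3/2},\qquad \nu_\cM\ll X^{o(1)}(1+LNU^{-3/2}).
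\]
Now \eqref{eq:dense} follows, because each of $MN/U$, $LN^2/U^2$ and $N/U^{1/2}$ is at least $J^{100}$.
\end{proof}

\section{A mean square estimate}\label{sec:meansquare}

In this section $|T|\leq X^{d+2}$, and all characters have modulus $\log^{O(1)}X$.

\begin{proposition}\label{prop:meansquare}
Let $1\ll L\leq U$, $N\geq X^{1/7}$ and $Y=LN\leq X$. Suppose that $Y\geq J^{100}U$ and $LN^2\geq J^{100}U^{3/2}$. Let $\alpha$ be divisor-bounded and supported on $l\asymp L$, and let $I\subset(N,2N]$ be an interval. Then
\[
\int_{T-U}^{T+U}\Big|\sum_l\alpha(l)l^{-it}\sum_{n\in I}w(n)\chi(n)n^{-it}\Big|^2\dd t\ll Y^2X^{-c}.
\]
\end{proposition}

\begin{proof}
Absorb $l^{-iT}$ into $\alpha$, and put $\psi(n)=\1_I(n)\chi(n)n^{-iT}$ and $\Phi(y)=\max\{0,1-|y|\}$. After majorising by the Fej\'er kernel, it suffices to show that
\begin{equation}\label{eq:quad}
\sum_{l,m,n,n'}\alpha(l)\overline{\alpha(m)}\,\psi(n)\overline{\psi(n')}\,w(n)w(n')\,\Phi\Big(U\log\frac{ln}{mn'}\Big)\ll\frac{Y^2}UX^{-c}.
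\end{equation}
By the divisor bound, the number of quadruples with $l,m\asymp L$, $n,n'\asymp N$ and $\log(ln/mn')\ll1/U$ is at most $X^{o(1)}Y^2/U$. We distinguish \emph{Case A}, where $N^2\geq UJ^6$, from \emph{Case B}, where $N^2<UJ^6$. In Case B we have $L\geq J^{94}N$.

\textbf{Step 1: Farey directions.} Take the Farey dissection of order $Q=N/J^3$. For $n,n'\in I$, the ratio $n'/n$ lies in the arc of exactly one reduced fraction $q'/q$ with $q\leq Q$. Then $q'\asymp q$, and
\[
k:=qn'-q'n\qquad\text{satisfies}\qquad |k|\leq2J^3.
\]
We rewrite \eqref{eq:quad} as $\sum_vS(v)$ over points $v=(l,m,n,n',q,q')$, where $S$ includes the condition that $n'/n$ lies in the arc of $q'/q$.

For given $n,n'\asymp N$, there are $O(1)$ primitive vectors $(q,q')$ with $1\leq q\leq Q$ and $|k|\leq2J^3$. Indeed, they lie in a convex set of area $O(1)$ containing the origin.

Call a point \emph{degenerate} if $k=0$, or if some $p\in\sP$ divides both $k$ and $qq'$. For each $(q,q')$ there are $O(J^3/P)$ degenerate values of $k$, and each arises from $O(N/q)$ pairs $(n,n')$. We claim that the support of $S$ contains at most $X^{o(1)}Y^2/(UP)$ degenerate points.

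In Case A, restrict to $q\asymp Q'\leq Q$. Then $lq-mq'\ll LQ'/U+LJ^3/N$. By the divisor bound there are at most $X^{o(1)}LQ'(1+LQ'/U+LJ^3/N)$ choices of $(l,m,q,q')$. Multiplying by $J^3N/(PQ')$ gives at most
\[
X^{o(1)}P^{-1}\big(J^3Y+Y^2/U+J^6L^2\big)\ll X^{o(1)}Y^2/(UP)
\]
points, as claimed.

In Case B, there are $O(N^2/P)$ degenerate pairs $(n,n')$. A pair with greatest common divisor $t$ goes with $\ll(1+Y/(Ut))(1+Lt/N)\ll L^2/U+Lt/N$ pairs $(l,m)$. The terms $Lt/N$ sum to $O(Y\log X)$ over all $(n,n')$, so the claim holds again.

\textbf{Step 2: The curves.} We use the curves
\[
\gamma(j)=(l+aj,\ m+bj,\ n+qj,\ n'+q'j,\ q,\ q'),\qquad \Theta(j)=\log\frac{(l+aj)(n+qj)}{(m+bj)(n'+q'j)}.
\]
The integer $k$ is constant along each curve. For $\cE(\lambda)$ we require that $(q,q')$ be primitive with $1\leq q\leq Q$, that $|k|\leq2J^3$, that $\gamma(0)$ be non-degenerate, and that
\[
l,m\in\Big[\frac L{C\lambda},C\lambda L\Big],\qquad n,n'\in\Big[\frac N{2\lambda},4\lambda N\Big],\qquad |\Theta(0)|\leq\frac{2\lambda}U,
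\]
where $C$ is a large constant. Then $n+qj$ and $n'+q'j$ are lines with different roots. Let $\Omega_0$ be the set of points satisfying these conditions for $\lambda=1/2$.

In Case A we take $a=b=0$. Then $\Theta(j)-\Theta(0)\ll J^4/N^2\leq1/(UJ^2)$ for $|j|\leq J$, and Lemma~\ref{lem:average} applies with $K=1$.

In Case B we put $Q_1=LN^2/(UJ^{10})$ and $\rho=L/(UJ^3)$, and require further that
\begin{equation}\label{eq:ab}
|a-lq'/n'|\leq\lambda Q_1,\qquad |m\Theta'(0)|\leq\lambda\rho.
\end{equation}
Write $\xi_1=a/l$, $\xi_2=q/n$, $\xi_3=b/m$, $\xi_4=q'/n'$, and $\tau=\Theta'(0)=\xi_1+\xi_2-\xi_3-\xi_4$. We have $\xi_i\ll J^{-3}$ and $\tau\ll1/(UJ^3)$. Moreover
\[
\tau_2:=\xi_1\xi_2-\xi_3\xi_4=(\xi_1-\xi_4)(\xi_2-\xi_4)+\tau\xi_4\ll\frac{Q_1}L\cdot\frac{J^3}{N^2}+\frac1{UJ^6}\ll\frac1{UJ^6}.
\]
Since
\[
\Theta(j)-\Theta(0)=\log\Big(1+\frac{\tau j+\tau_2j^2}{(1+\xi_3j)(1+\xi_4j)}\Big),
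\]
we obtain $\Theta(j)=\Theta(0)+O(1/(UJ^2))$ and $\Theta'(j)=\tau+O(1/(UJ^5))$ for $|j|\leq J$. The integer $an'-lq'$ is unchanged by shifts. This proves hypothesis (a) of Lemma~\ref{lem:average}.

To count the solutions of \eqref{eq:ab}, note that $(n,n')$ divides $k\neq0$. So $n/n'$ has reduced denominator $\gg N/J^3$, which exceeds $2J/\rho$. As $m/l=n/n'+O(1/U)$, for $1\leq h\leq2J/\rho$ we get
\[
\|hm/l\|\geq1/n'-O(J^4/L)\gg1/N\geq J^{89}\cdot J/Q_1.
\]
Lemma~\ref{lem:lattice} with $Z=J$ now gives hypothesis (b), with $K=4Q_1\rho=4Y^2/(U^2J^{13})$.

In both cases, writing $\cE=\cE(1)$, we conclude that
\[
\sum_vS(v)=\frac1K\sum_{\gamma\in\cE}\E_jS(\gamma(j))+O\Big(\frac{X^{o(1)}Y^2}{UP}\Big),\qquad |\cE|\ll KX^{o(1)}\frac{Y^2}U.
\]

\textbf{Step 3: Cancellation.} Along a curve, $\Phi(U\Theta(j))$ is constant up to $O(1/J)$. By Taylor expansion, $((n+qj)/(n'+q'j))^{-iT}$ is within $O(1/J)$ of a polynomial phase of degree at most $\lceil(d+2)/\kappa\rceil$. The conditions involving $I$ and the Farey arc restrict $j$ to an interval. So, up to an error $X^{o(1)}/J$,
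\[
S(\gamma(j))=\alpha(l+aj)\overline{\alpha(m+bj)}\,w(n+qj)w(n'+q'j)\,\phi_\gamma(j)
\]
with $\phi_\gamma$ structured. In Case A the first two factors are constant, and Lemma~\ref{lem:orth} finishes the proof.

In Case B we may assume that $|\cE|\geq KY^2/(UJ)\gg Y^4/(U^3J^{14})$. Regard $\gamma$ as an edge joining $l+aj$ to $m+bj$ and carrying two lines. There are $O(L^2)$ vertices. Both $(n,q)$ and $(n',q')$ divide $k$, so a root determines its line up to $O(J^3)$ choices. There are then $O(J^3)$ choices for $k$, and $O(J^3)$ choices for the other line. The two lines and one endpoint determine the other endpoint up to $O(1)$ choices, since $L\leq U$. Hence $\nu_\cL,\nu_\cM\ll J^9$. As
\[
\frac{|\cE|}{J^9L^2}\gg\frac{L^2N^4}{U^3J^{23}}\geq J^{177},
\]
Proposition~\ref{prop:walks} applies and gives \eqref{eq:quad}.
\end{proof}

\begin{definition}\label{def:factor}
A \emph{factor} of length $N\geq1/2$ is a function supported on $(N,2N]$ of one of three kinds:
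\begin{itemize}
\item the indicator of an interval (a \emph{smooth} factor);
\item $\mu$ restricted to an interval, with $N\ll X^{1/20}$;
\item a function $\sigma_i$ as in \eqref{eq:insert}, with $N=P$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:product}
Let $\mathcal B(t)$ be a product of $O(1)$ polynomials $\mathcal D_i(t)=\sum_nb_i(n)\chi_i(n)n^{-it}$, where $b_i$ is a factor of length $N_i$. Suppose that $Y=\prod N_i$ satisfies $X^{1/2}\log^{-O(1)}X\leq Y\leq X$. Then for every $A$,
\[
\int_{\substack{|t-T|\leq U\\ |t|\geq T_0}}|\mathcal B(t)|^2\dd t\ll\frac{Y^2}{\log^AX}.
\]
\end{proposition}

\begin{proof}
Let $c_0>0$ be a small constant, chosen in Case 3.

\textbf{Case 1: Some $N_i$ lies in $[X^{c_0},Y/U]$.} Apply Lemma~\ref{lem:pointwise} to $\mathcal D_i$, with partial summation for a prime factor, and \eqref{eq:MVT} to the remaining product. This works for any fixed $c_0>0$.

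\textbf{Case 2: Some $N_i$ exceeds $\max\{Y/U,X^{1/6-\eps/2}\}$.} This factor is smooth, and we expand it by \eqref{eq:insert}. With $N=N_i$ and $L=Y/N$, we have $L\leq U$ and $LN^2\geq X^{\eps/2}U^{3/2}$. So Proposition~\ref{prop:meansquare} handles the term $w\1_I$. By \eqref{eq:MVT}, the Cauchy--Schwarz inequality and divisor moments, the term $E$ contributes $\ll\Delta^{1/2}Y^2\log^{O(1)}X$. This is acceptable if $\Delta$ is a large negative power of $\log X$. Each of the other $O(1/\Delta)$ terms has a factor of length $P$, and is covered by Case 1.

\textbf{Case 3: The remaining case.} Since $Y/U\geq X^{1/18}$, every factor either has length less than $X^{c_0}$, or is smooth with length in $[X^{1/18},X^{1/6-\eps/2}]$. The range $|t|\leq X^{1/4}$ is treated as in Case 1, with $X^{1/4}$ in place of $U$.

For $|t|>X^{1/4}$, bound the short factors trivially. Let $\mathcal B'$ be the product of the others, of total length $Y'$. Let $\sigma=\sigma(t)$ be the largest value of $\log|\mathcal D_i(t)|/\log N_i$ among them, so that $|\mathcal B'(t)|\leq Y'^\sigma$. By Lemma~\ref{lem:pointwise}, $\sigma\leq1-c_1$ for some $c_1=c_1(d)>0$. Take $c_2$ from Lemma~\ref{lem:large}, and choose $c_0$ so small that $Y'^2\geq X^{1-c_2/2}$.

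The $t$ with $\sigma<0$ contribute $O(U)$ to $\int|\mathcal B'|^2$. Split the others into $O(\log X)$ classes according to the value of $\sigma$. By Lemma~\ref{lem:large}, each class contributes
\[
\ll X^{1-\sigma-c_2}Y'^{2\sigma}\leq X^{-c_2/2}Y'^2.\qedhere
\]
\end{proof}

\section{Higher order uniformity in short intervals}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:gowers} assuming Theorem~\ref{thm:nil}]
For $\mu$ this is the inverse theorem for the Gowers norms \cite{GTZ}. For $\Lambda-\Lambda_X^\sharp$ and $H\leq X^{1-\eps}$, we use the transferred inverse theorem as in \cite[Section 9]{MSTT}. The pseudorandom majorants constructed there need only $H\geq X^\eps$, so the exponent enters solely through the discorrelation estimate, which is Theorem~\ref{thm:nil}. Larger $H$ reduce to this range by \cite[Lemma 6.1]{MPPTW} and the argument following it.
\end{proof}

In the rest of this section, $f\in\{\mu,\Lambda-\Lambda_X^\sharp\}$ and $H\asymp X^{5/9+2\eps}$. By subdividing the interval and renaming $\eps$, it is enough to prove Theorem~\ref{thm:nil} for intervals $\cI\subset[X,2X]$ of this length.

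In bounding maximal sums of divisor-bounded functions, we may ignore progressions whose modulus exceeds $\log^CX$, or whose span is less than $\log^{-C}X$ times the length in question, for large $C$. This follows from the Cauchy--Schwarz inequality and Shiu's theorem.

\subsection{Combinatorial decomposition}
In the next lemma, exponents are measured in units of $1/9$.

\begin{lemma}\label{lem:comb}
Suppose that finitely many numbers in $[0,4)$ have sum $9$ and no subsum in $[4,5]$. Then they can be split into a single number $n>1$ and two groups with sums $l\leq m<4$, so that one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For some $R\in\{2,3,4\}$, we have $n\geq4/R$, $l+m\geq8-4/R$ and $2n+Rl\geq4R+4/R$.
\item $m+n\geq6$ and $l+2n\geq8$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m$ be the largest subsum below $4$. Let $n$ be any positive number outside the corresponding group, and put $l=9-m-n$. By maximality $m+n>5$. Hence $n>1$ and $l<4$, and then $l,n\leq m$. Also $l+n>5$.

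If $n\leq3/2$, then (i) holds with $R=4$, since $2n+4l>20-2n\geq17$. If $3/2<n\leq5/3$, it holds with $R=3$, since $2n+3l>15-n\geq40/3$. If $2\leq n\leq3$, it holds with $R=2$. If $n>3$, then $m>3$ and (ii) holds.

We are left with the case that every possible $n$ lies in $(5/3,2)$. These numbers have sum greater than $5$, so there are at least three of them. Take $n$ to be the smallest. Then $2n+3l\geq8n>40/3$, and (i) holds with $R=3$.
\end{proof}

\begin{definition}
A \emph{type I component} is a function $\alpha*1$ or $\alpha*\log$, with $\alpha$ divisor-bounded and supported on $[1,X^{0.46}]$. A \emph{type II component} is a convolution of $O(1)$ factors whose lengths have product $\asymp X$ and have a subproduct in $[U,X/U]$.
\end{definition}

\begin{proposition}[Reduction to type I and type II]\label{prop:reduction}
For each $A\geq1$ there is a linear combination $\tilde f$ of $\log^{O(1)}X$ components, with coefficients of size $\log^{O(1)}X$, such that
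\[
\Big|\sum_{n\in\cI}(f-\tilde f)(n)F(g(n)\Gamma)\Big|^*\ll\frac{H_0+|\cI|}{\log^AX}
\]
for all intervals $\cI\subset[X,4X]$ and all admissible nilsequences with Lipschitz norm at most $\log^AX$.
\end{proposition}

\begin{proof}
We may assume that $|\cI|\leq H_0$. By the fundamental lemma of the sieve, with level $X^{1/4}$, the function $\Lambda_X^\sharp$ equals a type I component up to an error whose $\ell^1$ norm on $\cI$ is $\ll H_0\log^{-2A}X$.

Apply Heath-Brown's identity with parameter $20$ to $\Lambda$ or $\mu$ (see \cite[Lemma 2.16]{MSTT}), and split every variable dyadically. Suppose that in some term all lengths but one have product at most $X^{0.45}$. The remaining variable then has coefficient $1$ or $\log$, and summing over its dyadic ranges gives a type I component. In every other term all lengths are $\ll X^{0.55}$. In these terms we approximate the logarithm, to within a large negative power of $\log X$, by a step function. We are left with convolutions of factors.

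Let $h$ be such a convolution which is not a type II component. All its lengths are less than $U$. Round lengths below $1$ up to $1$, and apply Lemma~\ref{lem:comb} to their logarithms, normalised to have sum $9$. This gives $h=\alpha*\beta*\1_I$, with lengths $L,M,N<U$. The last factor is smooth because $N\gg X^{1/9}$. The inequalities in Lemma~\ref{lem:comb} are those of Proposition~\ref{prop:trilinear} with $X^{4/9}$ in place of $U$ and a constant in place of $J^{100}$. Since $X^{\eps/4}\geq J^{250}$, the hypotheses of that proposition hold.

Now expand $\1_I$ by \eqref{eq:insert}. The term $\alpha*\beta*(w\1_I)$ is negligible by Proposition~\ref{prop:trilinear}. Since $H_0/N\geq X^{1/9}$, Shiu's theorem shows that $\alpha*\beta*E$ has $\ell^1$ norm $\ll\Delta H_0\log^{O(1)}X$ on $\cI$, with an exponent independent of $\Delta$. So $h$ may be replaced by $O(1/\Delta)$ convolutions, each with one more factor of length $P$.

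Repeat this for all terms that are not yet of type II. The process stops after $O(1/\eta)$ rounds, as the product of the lengths remains $\asymp X$. In each round we take $\Delta$ to be a negative power of $\log X$ that is small enough in terms of $A$ and of the number and coefficients of the terms already present.
\end{proof}

\subsection{Major arcs}

\begin{proposition}\label{prop:major}
Let $\cI\subset[X,2X]$ be an interval of length $H$, and let $A\geq1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $h$ is a type II component and $(X/H)\log^CX\leq|T|\leq X^{d+2}$, with $C$ large in terms of $A$, then $|\sum_{n\in\cI}h(n)n^{iT}|^*\ll H\log^{-A}X$.
\item We have $|\sum_{n\in\cI}f(n)|^*\ll H\log^{-A}X$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to consider progressions $n\equiv a\pmod q$, $x<n\leq x+y$, with $q\leq\log^{O(1)}X$ and $y\geq H\log^{-O(1)}X$. Let $h=b_1*\dots*b_k$ be a type II component, and put $\mathcal D(t)=\sum_{n\equiv a\,(q)}h(n)n^{-it}$.

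Let $e=(a,q)$, and detect the class of $n/e$ modulo $q/e$ by characters. For $n=n_1\cdots n_k$, sort the terms by $e_1=(n_1,e)$, $e_2=(n_2,e/e_1)$, and so on. This bounds $|\mathcal D(t)|$ by a sum of $\log^{O(1)}X$ products
\[
\prod_{i\leq k}\Big|\sum_nb_i(e_in)\chi_i(n)n^{-it}\Big|,
\]
where $e_1\cdots e_k=e$ and the $\chi_i$ have moduli dividing $q$. Each inner sum is zero or has the form allowed in Proposition~\ref{prop:product}. For a M\"obius factor we use $\mu(e_in)=\mu(e_i)\mu(n)\1_{(n,e_i)=1}$, and for a prime factor only $e_i=1$ contributes.

Group each product into two parts, of lengths at least $X^{1/2}\log^{-O(1)}X$ and $U\log^{-O(1)}X$. By the Cauchy--Schwarz inequality, \eqref{eq:MVT} and Proposition~\ref{prop:product}, for $|T|\leq X^{d+2}$ and every $A'$ we have
\begin{equation}\label{eq:Dbounds}
\int_{|t+T|\leq U}|\mathcal D(t)|\dd t\ll X\log^{O(1)}X,\qquad \int_{\substack{|t+T|\leq U\\|t|\geq T_0}}|\mathcal D(t)|\dd t\ll\frac X{\log^{A'}X}.
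\end{equation}
For $y\leq X$, Perron's formula gives
\begin{equation}\label{eq:perron}
\sum_{\substack{x<n\leq x+y\\ n\equiv a\,(q)}}h(n)n^{iT}=\frac1{2\pi}\int_{-U}^U\mathcal D(t-T)\frac{(x+y)^{it}-x^{it}}{it}\dd t+O(H_0X^{o(1)}).
\end{equation}
The kernel is $\ll\min\{y/X,1/|t|\}$. By \eqref{eq:Dbounds}, the range $|t-T|\geq T_0$ contributes $O(y\log^{-A'}X)$. Under the hypothesis of (i), the remaining range contributes $\ll X|T|^{-1}\log^{O(1)}X$. This proves (i).

For (ii), take $T=0$ and put $y'=X/T_0^3$. If $y\leq y'$ and $|t|\leq T_0$, the kernel is $yx^{it-1}(1+O(T_0^{-2}))$. So \eqref{eq:perron}, applied for $y$ and for $y'$, gives
\begin{equation}\label{eq:compare}
\frac1y\sum_{\substack{x<n\leq x+y\\ n\equiv a\,(q)}}h(n)=\frac1{y'}\sum_{\substack{x<n\leq x+y'\\ n\equiv a\,(q)}}h(n)+O(\log^{-A'}X).
\end{equation}
For a type I component, \eqref{eq:compare} follows by summing over the long variable first; the error is $O(X^{0.46+o(1)}/y+T_0^{-1})$. Thus \eqref{eq:compare} holds for $\tilde f$. By Proposition~\ref{prop:reduction} with $F=1$, it holds for $f$, with any fixed power of $\log X$ saved. For $f$, the average on the right is $O(\log^{-A}X)$ by the Siegel--Walfisz theorem and the fundamental lemma.
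\end{proof}

\subsection{Proof of Theorem~\ref{thm:nil}}
We quote \cite[Theorem 4.2(i)--(iii)]{MSTT} in the form we need. That theorem has a further alternative, in which $H$ is small. It cannot occur here, since $H\gg X^\eps\max\{X^{0.46},X/U\}$. Smoothness norms and total variation norms are as in \cite{MSTT}.

\begin{lemma}[Inverse theorem]\label{lem:inverse}
Let $F(g(n)\Gamma)$ be admissible. Suppose that $G$ has one-dimensional centre, and that $F$ oscillates with a non-trivial central frequency of size $\log^{O(1)}X$. Let $h$ be a component with $|\sum_{n\in\cI}h(n)F(g(n)\Gamma)|^*\geq H\log^{-O(1)}X$. Then one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is a non-trivial horizontal character $\psi$ of size $\log^{O(1)}X$ with $\|\psi\circ g\|_{C^\infty(\cI)}\leq\log^{O(1)}X$.
\item The component $h$ is of type II, and $F(g(n)\Gamma)$ is a constant multiple of a polynomial phase $e(\wp(n))$. Moreover $\|e(\wp(n))n^{-iT}\|_{\mathrm{TV}(\cI;q)}\leq\log^{O(1)}X$ for some $q\leq\log^{O(1)}X$ and some $|T|\leq(X/H)^{d+1}\log^{O(1)}X$.
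\end{enumerate}
\end{lemma}

If $\delta<\log^{-A}X$, Theorem~\ref{thm:nil} follows from the trivial bound $\delta^{-1}H\log X$. It therefore suffices to show that
\begin{equation}\label{eq:goal}
\Big|\sum_{n\in\cI}f(n)F(g(n)\Gamma)\Big|^*\ll H\log^{-A}X
\end{equation}
for every $A$ and every admissible nilsequence. We follow the induction on $\dim G$ in \cite[Section 4.2]{MSTT} and \cite[Section 6]{MPPTW}. Dimension zero is Proposition~\ref{prop:major}(ii).

By \cite[Proposition 2.9]{MSTT}, the function $F$ is, up to a uniform error $O(\log^{-A-1}X)$, a sum of $\log^{O(1)}X$ functions oscillating with central frequencies. Their Lipschitz norms and frequencies are of size $\log^{O(1)}X$. As $A$ is arbitrary, we may assume that $F$ is one of them. If the kernel of its frequency has positive dimension, then $F$ descends to a quotient nilmanifold of smaller dimension and complexity $\log^{O(1)}X$, and the induction hypothesis applies. So we may assume that the centre is one-dimensional and the frequency is non-trivial.

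Suppose that the left side of \eqref{eq:goal} exceeds $H\log^{-A}X$. By Proposition~\ref{prop:reduction}, some component $h$ satisfies the hypothesis of Lemma~\ref{lem:inverse}.

In case (a), \cite[Lemma 2.11]{MSTT} factors $g=g_1g'g_2$, where $g_1$ is smooth, $g_2$ is rational and $g'$ takes values in $\ker\psi$. All bounds here are $\log^{O(1)}X$. We freeze $g_1$ and $g_2$ as in \cite[Section 4.2]{MSTT}. This splits $\cI$ into $\log^{O(1)}X$ progressions, on each of which $F(g(n)\Gamma)$ is within $O(\log^{-A-2}X)$ of an admissible nilsequence of smaller dimension. The induction hypothesis, with a large enough exponent, bounds the left side of \eqref{eq:goal} by $O(H\log^{-A-1}X)$. This is a contradiction.

In case (b), summation by parts \cite[Lemma 2.2(iii)]{MSTT} gives
\[
\Big|\sum_{n\in\cI}h(n)n^{iT}\Big|^*\geq H\log^{-O(1)}X,\qquad \Big|\sum_{n\in\cI}f(n)n^{iT}\Big|^*\geq H\log^{-O(1)}X.
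\]
By the first inequality and Proposition~\ref{prop:major}(i), we have $|T|\leq(X/H)\log^{O(1)}X$. Then $n^{iT}$ has total variation $\log^{O(1)}X$ on $\cI$. A second summation by parts gives $|\sum_{n\in\cI}f(n)|^*\geq H\log^{-O(1)}X$, contrary to Proposition~\ref{prop:major}(ii). This proves \eqref{eq:goal}, and with it Theorem~\ref{thm:nil}.\qed

\section{Counting lemmas}\label{sec:counting}

\begin{proof}[Proof of Lemma~\ref{lem:lattice}]
Dirichlet's theorem gives a reduced fraction $h'/h$ with $1\leq h\leq Q/Z$ and $|h\theta-h'|<Z/Q\leq1/h$. By hypothesis $h>Z/\rho$. As $a$ runs over $h$ consecutive integers, the points $\theta a+\theta_0$ modulo $1$ lie within $1/h$ of $h$ equally spaced points, one near each. Such a block therefore contributes $2\rho h+O(1)$ pairs. The total is
\[
2\rho Q+O(Q/h+\rho h+1)=2\rho Q(1+O(1/Z)).
\]
For the last assertion, apply this result with $(p\theta,Q/p,Z/p)$ in place of $(\theta,Q,Z)$.
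\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bad}]
For each pair being counted there are coprime integers $h,b$ with $1\leq h\leq h_0$ and $|hv_2-bv_1|\ll W$. Since $W=o(V_2)$, we have $b\geq1$ and $b\asymp hV_2/V_1$. Fix $h$ and $b$, and put
\[
z=hv_2+bv_1\asymp hV_2,\qquad y=hv_2-bv_1\ll W.
\]
Then
\begin{equation}\label{eq:hyperbola}
z^2-y^2=4hbY(1+O(1/U)).
\end{equation}
So $z$ takes $O(1+hV_2/U+W^2/(hV_2))=O(J^{11}+W^2/(hV_2))$ values.

For each $z$, the real $y\ll W$ satisfying \eqref{eq:hyperbola} form a union $S_z$ of at most two intervals. The values of $y$ that come from integer pairs $(v_1,v_2)$ lie in one residue class modulo $2hb$, so there are $O(1+|S_z|/(hb))$ of them. A given real $y$ lies in $S_z$ for $O(1+hV_2/U)=O(J^{11})$ integers $z$, whence $\sum_z|S_z|\ll J^{11}W$. The number of pairs for given $h,b$ is therefore
\[
\ll J^{11}+\frac{W^2}{hV_2}+\frac{J^{11}W}{hb}.
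\]
Summing over $h\leq h_0$ and $1\leq b\ll hV_2/V_1$ gives
\[
\ll\frac{J^{33}U^2}{V_1V_2}+\frac{J^{11}UW^2}{V_1V_2}+J^{11}W\log^2X.
\]
This is $O(J^{12}W)$, because $V_1V_2\geq J^{100}U^{2-1/R}$ and $U^{1/R}\leq W$.
\end{proof}

\end{document}
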